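\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\title{Extremal $\mathcal{H}$-intersecting families for linear hypergraphs of large uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cH$ be a $k$-uniform hypergraph on $n$ points. Chung, Frankl, Graham and Shearer asked when the largest families whose pairwise intersections contain an edge of $\cH$ are kernel systems, that is, consist of the $2^{n-k}$ supersets of one edge. We prove that this is so for every linear hypergraph, once $k$ exceeds an absolute constant. More generally, it is so whenever every pair of points lies in at most $\Delta$ edges and distinct edges share at most $ck/(\log\Delta)^7$ points. No symmetry is assumed, and $n$ is arbitrary. We also determine the extremal cross-intersecting pairs.
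\end{abstract}

\section{Introduction}
How large can a family of subsets of an $n$-set be, if any two of its members have $k$ common points? This is the non-uniform counterpart of the problem of Erd\H os, Ko and Rado \cite{EKR61}, and it was solved by Katona \cite{K64}. For $k\ge2$, fixing $k$ points is far from optimal. It gives density $2^{-k}$, while the sets of size at least $(n+k)/2$ have density tending to $\frac12$ as $n$ grows.

The answer can change completely if only certain $k$-sets are accepted. Let $\cH$ be a $k$-uniform hypergraph on an $n$-set $X$. Families $\cF,\cG\subseteq2^X$ are {\it cross $\cH$-intersecting} if $A\cap B$ contains an edge of $\cH$ for all $A\in\cF$ and $B\in\cG$. When $\cF=\cG$, we call $\cF$ {\it $\cH$-intersecting}. The supersets of a fixed edge form a {\it kernel system}. Motivated by conjectures of Simonovits and S\'os on triangles and on three-term arithmetic progressions, Chung, Frankl, Graham and Shearer \cite{CFGS86} posed the general problem of finding the largest $\cH$-intersecting families, and of deciding for which $\cH$ they are kernel systems.

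The best known result on this problem is due to Ellis, Filmus and Friedgut \cite{EFF12}. They showed that kernel systems are optimal when $\cH$ consists of the triangles of a complete graph, and also when it consists of the lines of a projective space over $\mathbb F_2$. Both hypergraphs are {\it linear}: two edges share at most one point. One is led to ask whether linearity alone is enough.

\begin{question}\label{q_linear}
For which $k$ does every linear $k$-uniform hypergraph $\cH$ on $n$ points have the property that $|\cF|\le2^{n-k}$ for all $\cH$-intersecting families $\cF$?
\end{question}

This is the linear case of the problem in \cite{CFGS86}, though we have not seen it singled out before. The property fails for $k=2$, since for $\cH=K_4$ the sets of size at least three have density $\frac5{16}$.

Earlier exact results concern particular hypergraphs. Berger and Zhao \cite{BZ23} treated the copies of $K_4$ in a complete graph, and Fang and Huang \cite{FH26} recently treated the copies of $K_t$ for all large $t$. The translates of a set in a cyclic group were studied in \cite{CFGS86,GW89,FGHK90}. These proofs rely on colourings or linear representations of the hypergraph. A linear hypergraph need not have anything of the kind, as all of its independent sets may have density $o(1)$.

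In that situation, even an improvement on the trivial density bound $\frac12$ is recent. Gillott \cite{G26} obtained one for cycles and for four-term progressions. Keevash \cite{K26} obtained one for every $3$-uniform hypergraph with bounded codegrees, and hence for three-term progressions. Intersections containing progressions are studied further by Kupavskii, Noskov, Sokolov and Terekhov \cite{KNST26}. To our knowledge, the property in Question \ref{q_linear} was not known for any $k\ge2$. We prove it for all but finitely many $k$.

\begin{theorem}\label{thm_linear}
There is a constant $k_0$ with the following property. If $k\ge k_0$ and $\cH$ is a linear $k$-uniform hypergraph on $n$ points, then every $\cH$-intersecting family has at most $2^{n-k}$ members. Only the kernel systems attain this bound.
\end{theorem}

The proof works in Keevash's setting of bounded codegrees, where it allows two edges to share a constant proportion of their points. Theorem \ref{thm_linear} is the case $\Delta=2$, $\ell=1$, $\cF=\cG$ of the following statement.

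\begin{theorem}\label{thm_main}
There is an absolute constant $c>0$ with the following property. Let $\Delta\ge2$ and $1\le\ell\le ck/(\log\Delta)^7$. Let $\cH$ be a $k$-uniform hypergraph on $n$ points in which every pair of points lies in at most $\Delta$ edges, and distinct edges share at most $\ell$ points. If $\cF$ and $\cG$ are cross $\cH$-intersecting, then
$$|\cF|\,|\cG|\le4^{n-k},$$
with equality if and only if $\cF=\cG$ is a kernel system.
\end{theorem}

Our strategy is taken from Fang and Huang \cite{FH26}, who build on the spectral method of \cite{F08,EFF12}. They first construct exact weights for Hoffman's bound on a small scale, by summing a Neumann series. They then use interpolation to pass to every scale without changing the values that make the bound tight. Their second step depends on random quotients of complete graphs, which have no analogue for a general hypergraph. We replace it by a damping sequence, and we construct the small-scale weights as a product with one factor for each edge.

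Section \ref{sec_reduction} reduces Theorem \ref{thm_main} to the existence of a suitable function on $2^X$. Section \ref{sec_small} constructs a function that behaves correctly on sets of size $O_\Delta(k)$. Section \ref{sec_interpolation} proves an interpolation lemma, which is used in Section \ref{sec_large} to handle all sets. Applications are given in Section \ref{sec_applications}, and Section \ref{sec_concluding} discusses what remains open.

\section{Reduction to a Fourier problem}\label{sec_reduction}
For $u:2^X\to\mathbb R$, we write
$$\widehat u(S)=2^{-n}\sum_{A\subseteq X}u(A)(-1)^{|S\cap A|},\qquad(\zeta u)(T)=\sum_{S\subseteq T}u(S).$$

\begin{theorem}\label{thm_key}
There is $L_0$ such that the following holds for all integers $L\ge L_0$ and $k\ge L^7$. Let $\cH$ be a $k$-uniform hypergraph on $X$ in which every pair of points lies in at most $e^L$ edges, and distinct edges share at most $k/L^7$ points. Then there is $g:2^X\to\mathbb R$ such that\\
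(1) $(\zeta g)(T)=0$ whenever $T$ contains an edge,\\
(2) $g(\emptyset)=2^k-1$,\\
(3) $|g(S)|\le1$ when $0<|S|\le k$,\\
(4) $|g(S)|\le2^{-k/2}$ when $|S|>k$.
\end{theorem}

We prove Theorem \ref{thm_key} in Sections \ref{sec_small}--\ref{sec_large}. The deduction below is the usual weighted Hoffman bound, and the treatment of equality through a minimal member follows \cite{FH26}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume $L_0\ge2$ is an integer. Put $c=(2L_0)^{-7}$ and $L=\max(L_0,\lceil\log\Delta\rceil)$. Then $L\le2L_0\log\Delta$, so $1\le\ell\le k/L^7$ and Theorem \ref{thm_key} provides a function $g$. For $C\subseteq X$, let $K(C)=\sum_Sg(S)(-1)^{|S\cap C|}$. Expanding $(-1)^{|S\cap C|}=\prod_{x\in C}(2\cdot1_{x\notin S}-1)$ gives
$$K(C)=\sum_{C'\subseteq C}2^{|C'|}(-1)^{|C\setminus C'|}(\zeta g)(X\setminus C').$$
By (1), $K(C)=0$ whenever $X\setminus C$ contains an edge. In particular, $K(A\triangle B)=0$ for $A\in\cF$ and $B\in\cG$.

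We may assume both families are nonempty. Let $f_1,f_2$ be their indicator functions and $\alpha,\beta$ their densities. Neither family contains $\emptyset$, so $0<\alpha,\beta<1$. We have
$$0=4^{-n}\sum_{A\in\cF,\,B\in\cG}K(A\triangle B)=\sum_Sg(S)\widehat{f_1}(S)\widehat{f_2}(S).$$
Separate the term $S=\emptyset$, and apply the Cauchy--Schwarz inequality and Parseval's identity:
\begin{align*}
(2^k-1)\alpha\beta&\le\prod_{i=1}^2\Big(\sum_{S\ne\emptyset}|g(S)|\widehat{f_i}(S)^2\Big)^{1/2}\\
&\le\sqrt{\alpha(1-\alpha)\beta(1-\beta)}\le\sqrt{\alpha\beta}\,\big(1-\sqrt{\alpha\beta}\big).
\end{align*}
Hence $\sqrt{\alpha\beta}\le2^{-k}$.

Suppose that equality holds. By (4), both Fourier transforms vanish on sets of size greater than $k$. Thus $f_1$ and $f_2$ are multilinear polynomials of degree at most $k$ in the $0/1$ coordinates. If $A$ is an inclusion-minimal member of $\cF$, then the monomial indexed by $A$ has coefficient $\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}f_1(A')=1$, so $|A|\le k$. Likewise $\cG$ has a member $B$ with $|B|\le k$. Since $A\cap B$ contains an edge, $A=B$ is an edge. Every member of either family must contain this edge, and comparing sizes shows that both families equal its kernel system. The converse is clear.
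\end{proof}

\section{Constructing the function on small sets}\label{sec_small}
From now on $\cH$ is as in Theorem \ref{thm_key}, and $L_0$ is large enough for every estimate below. We fix
$$r=\lceil k/L\rceil,\qquad N=kL,\qquad M=kL^4,\qquad m=2L^5.$$

\begin{theorem}\label{thm_small}
There is $g_0:2^X\to\mathbb R$ such that\\
(1) $(\zeta g_0)(T)=0$ whenever $T$ contains an edge,\\
(2) $g_0(\emptyset)=2^k-1$,\\
(3) $g_0(S)=-1$ if $S\ne\emptyset$ has at most $r$ points or is contained in an edge,\\
(4) $|g_0(S)|\le2^{-3k/5}$ for every other nonempty $S$ with $|S|\le M$.
\end{theorem}

Let us explain the construction first. We work with the {\it union convolution}
$$(u*v)(S)=\sum_{U\cup V=S}u(U)v(V),$$
which is the product in the M\"obius algebra \cite{S67} of the Boolean lattice. It is commutative and associative, and its identity is the indicator $\delta$ of the empty set. It satisfies $\zeta(u*v)=\zeta u\cdot\zeta v$, and $(u*v)(S)$ depends only on the values of $u$ and $v$ on subsets of $S$.

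If $\nu_E$ is a probability distribution on the subsets of an edge $E$, then $\zeta(\delta-\nu_E)$ vanishes on all supersets of $E$. So (1) holds for any convolution that has such a factor for each edge. We will choose $\nu_E$ to be nearly uniform on the subsets of $E$ with more than $r$ points. A small set then feels only a few factors, however many edges pass through its points.

Let $1_{\le r}$ and $1_{>r}$ be the indicators of the sets of size at most $r$ and greater than $r$, and put $b_0=2^k\delta-1_{\le r}$. For $|S|\le M$ we have
\begin{equation}\label{eq_pairs}
\#\{(U,V):U\cup V=S,\ |U|\le r\}\le2^r\Big(\frac{eM}r\Big)^r\le(2eL^5)^{2k/L}\le2^{k/10}.
\end{equation}

\begin{lemma}\label{lem_nu}
For each edge $E$ there is a probability distribution $\nu_E$, supported on $\{U\subseteq E:|U|>r\}$, whose values on these sets lie in $[2^{-k},2^{1-k}]$, and which satisfies $b_0*\nu_E=1_{>r}$ on $2^E$.
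\end{lemma}
\begin{proof}
Consider the operator $Pu=2^{-k}(1_{\le r}*u)$ on functions $u:2^E\to\mathbb R$. It preserves nonnegativity, and it preserves the property of vanishing on sets of size at most $r$. By \eqref{eq_pairs}, $\|Pu\|_\infty\le\frac12\|u\|_\infty$. Hence the series
$$\nu_E=\sum_{j\ge0}P^j(2^{-k}1_{>r})$$
converges, and its sum has the stated support and bounds. Moreover $b_0*\nu_E=2^k(\nu_E-P\nu_E)=1_{>r}$ on $2^E$. Applying $\zeta$ at $E$ gives
$$(\zeta b_0)(E)\cdot(\zeta\nu_E)(E)=\#\{U\subseteq E:|U|>r\}=(\zeta b_0)(E)>0.$$
So $\nu_E$ has total mass $1$.
\end{proof}

Extend each $\nu_E$ by zero to $2^X$. Let $h$ be the union convolution of the functions $\delta-\nu_E$ over all $E\in\cH$. Then $h(\emptyset)=1$, and
\begin{equation}\label{eq_vanish}
(\zeta h)(T)=0\quad\text{whenever $T$ contains an edge.}
\end{equation}
Call an edge $E$ {\it heavy} for $S$ if $|E\cap S|>r$. On subsets of $S$, the factors of all other edges agree with $\delta$ and can be omitted.

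\begin{lemma}\label{lem_h}
Let $|S|\le M$. Then $\sum_{W\subseteq S}|h(W)|\le2^k$. If $S$ cannot be covered by fewer than $j$ edges, where $j\ge1$, then $|h(S)|\le2\cdot2^{-0.9kj}$.
\end{lemma}
\begin{proof}
Put $\ell=k/L^7$, so that $m\ell=2k/L^2\le r$. If $m$ edges were heavy for $S$, we would have $|S|>mr-\binom m2\ell\ge mr/2\ge M$. So fewer than $m$ edges are heavy. Each factor has $\ell^1$-norm at most $2$, and this norm is submultiplicative under $*$. Since $m\le k$, the first bound follows.

For the second, expand
$$h(S)=\sum_{\cE}(-1)^{|\cE|}\sum_{(U_E)}\prod_{E\in\cE}\nu_E(U_E),$$
where $\cE$ runs over sets of heavy edges, and $(U_E)_{E\in\cE}$ runs over tuples with $U_E\subseteq E$ and $\bigcup_EU_E=S$. Only terms with $|\cE|\ge j$ occur. A point of $E$ that lies in no other edge of $\cE$ belongs to $U_E$ exactly when it belongs to $S$. This leaves at most $2^{m\ell}$ choices for each $U_E$. Therefore
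$$|h(S)|\le\sum_{i\ge j}\big(m\,2^{m\ell+1-k}\big)^i\le\sum_{i\ge j}2^{-0.9ki}\le2\cdot2^{-0.9kj}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_small}]
Let $g_0=b_0*h$. Property (1) follows from \eqref{eq_vanish}. If $|S|\le r$, then no edge is heavy for $S$, so $g_0(S)=b_0(S)$. If $S$ lies in an edge $E$, then no other edge is heavy for $S$, and Lemma \ref{lem_nu} gives
$$g_0(S)=b_0(S)-(b_0*\nu_E)(S)=2^k\delta(S)-1.$$
This proves (2) and (3).

Finally, suppose that $r<|S|\le M$ and that $S$ lies in no edge. We have $g_0(S)=2^kh(S)-(1_{\le r}*h)(S)$. Lemma \ref{lem_h} applies to $h(S)$ with $j=2$. The convolution involves $h$ only at nonempty subsets of $S$, where the lemma applies with $j=1$. Together with \eqref{eq_pairs}, this gives
$$|g_0(S)|\le2^k\cdot2\cdot2^{-1.8k}+2^{k/10}\cdot2\cdot2^{-0.9k}\le2^{-3k/5}.\qedhere$$
\end{proof}

\section{An interpolation lemma}\label{sec_interpolation}
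We have no control of $g_0$ on large sets, where the number of heavy edges is unbounded. To obtain it, we modify $b_0$. Note that $(\zeta b_0)(T)=p(|T|)$, where
$$p(t)=2^k-\sum_{i=0}^r\binom ti.$$
We will replace $p$ by a sequence that agrees with it for $t\le k$ and has very small high-order differences. The square root in part (3) below is the one familiar from approximate inclusion--exclusion \cite{LN90} and from polynomial approximations of the OR function \cite{NS94}.

Let $Df(t)=f(t+1)-f(t)$. For $s>M$ and $0\le w\le s$, define
\begin{equation}\label{eq_z}
z=z(s,w)=\frac{32N}{w+\sqrt{Ns}}.
\end{equation}
Writing $\sigma=s/k>L^4$, we have
\begin{equation}\label{eq_zbounds}
z\le32\sqrt{L/\sigma}\le32\sigma^{-3/8}\le\sigma^{-1/4}\le\tfrac15,\qquad zw\le32N.
\end{equation}

\begin{lemma}\label{lem_interpolation}
There is a real sequence $(A(t))_{t\ge0}$ with $A(t)=p(t)$ for $0\le t\le k$, such that for all integers $a,w\ge0$ with $s=a+w>k$,\\
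(1) $|D^aA(w)-D^ap(w)|\le e^{-N/4}$ if $s\le N/10$,\\
(2) $|D^aA(w)|\le(8s/k)^{2k}e^{-\min(a,N)/2}$,\\
(3) $|D^aA(w)|\le2^{-k}(z/2)^w$ if $s>M$.
\end{lemma}
\begin{proof}
We first construct a damping sequence $\lambda$, and then correct its initial values by interpolation.

Let $Z$ be $N$ plus a sum of $N$ independent uniform variables on $[0,1]$, so that $N\le Z\le2N$. Given $Z$, let $Y$ be Poisson with mean $Z$. Put $\lambda(t)=\mathbb P(Y>t)$ and
$$G(u)=\mathbb Eu^Y=\mathbb Ee^{Z(u-1)}=e^{N(u-1)}\Big(\frac{e^{u-1}-1}{u-1}\Big)^N.$$
We claim that for all integers $a,w\ge0$ and all real $R\ge3$,
\begin{align}
|D^a(\lambda-1)(w)|&\le e^{-N/3}\quad\text{if }a+w\le N/10,\label{eq_l1}\\
|D^a\lambda(w)|&\le2e^{-\min(a,N)/2},\label{eq_l2}\\
|D^a\lambda(w)|&\le R^{-w}(3/R)^N\exp\big(R\max(0,2N-a/R^2)\big).\label{eq_l3}
\end{align}

Write $s=a+w$. The generating function of $\lambda$ is the entire function $(1-G(u))/(1-u)$. Hence $D^a\lambda(w)$ is the coefficient of $u^s$ in $(1-u)^{a-1}(1-G(u))$. As $(1-u)^{a-1}u^{-s-1}=O(|u|^{-2})$ at infinity, we obtain
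\begin{equation}\label{eq_cauchy}
D^a\lambda(w)=-\frac1{2\pi i}\oint_{|u|=\rho}\frac{(1-u)^{a-1}G(u)}{u^{s+1}}\,du.
\end{equation}
This holds for all $\rho>1$, and for all $\rho>0$ when $a\ge1$.

If $a=0$, then \eqref{eq_l2} is trivial, and \eqref{eq_l1} follows from
$$\mathbb P(Y\le w)\le10^wG(1/10)\le10^{N/10}e^{-0.9N}.$$
Let $a\ge1$. Condition on $Z$, so that $G(u)$ is replaced by $e^{Z(u-1)}$, and take $\rho^2=s/Z$. On the circle, $\operatorname{Re}u-1=(\rho^2-1-v^2)/2$, where $v=|1-u|$. The conditional integral in \eqref{eq_cauchy} therefore has modulus at most
$$\rho^{-s}e^{Z(\rho^2-1)/2}\max_{v\ge0}v^{a-1}e^{-Zv^2/2}=\exp\Big(\frac{\psi(s)-\psi(a-1)-Z}2\Big),$$
where $\psi(x)=x\log(eZ/x)$ and $\psi(0)=0$. The function $\psi$ increases up to $\psi(Z)=Z$ and then decreases, and $\psi(x)\ge x$ on $[0,Z]$. So the exponent is at most $-(a-1)/2$ if $a-1\le Z$, and at most $-Z/2$ otherwise. If $s\le N/10$, then $\psi(s)\le\psi(Z/10)\le Z/3$ and the exponent is at most $-Z/3$. Averaging over $Z$ proves \eqref{eq_l1} and \eqref{eq_l2}.

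For \eqref{eq_l3}, note that $|G(u)|\le1$ when $\operatorname{Re}u\le\frac12$. We may therefore move the contour in \eqref{eq_cauchy} to the boundary of the region $\{|u|\le R\}\cup\{\operatorname{Re}u\le\frac12\}$. This boundary consists of an arc and two vertical rays. On it, put $x=\operatorname{Re}u-\frac12\in[0,R]$. Then $|1-u|\ge\frac23|u|\ge\frac23R$ and $|1-u|^2=|u|^2-2x$. Since $x=0$ on the rays and $|u|=R$ on the arc,
$$|G(u)|\le(3/R)^Ne^{2Nx},\qquad|1-u|^a|u|^{-a}\le e^{-ax/R^2}.$$
The integrand is thus at most $\frac32|u|^{-2}$ times the right side of \eqref{eq_l3}. As $\int|u|^{-2}|du|\le2$ along the contour, \eqref{eq_l3} follows.

Now let $Q$ be the polynomial of degree at most $k$ with $Q(t)=p(t)/\lambda(t)$ for $0\le t\le k$, and set $A=Q\lambda$. At these nodes $0\le p\le2^k$, so \eqref{eq_l1} gives
$$|Q|\le2^{k+1},\qquad|Q-p|\le2^{k+1}e^{-N/3}.$$
Suppose that a polynomial $F$ of degree at most $k$ satisfies $|F|\le\varepsilon$ at the nodes, and let $s=a+w>k$. Then $|D^jF(0)|\le2^k\varepsilon$ for all $j$. By Newton's formula, $|D^iF(t)|\le2^k\varepsilon(es/k)^k$ for all $i$ and all integers $0\le t\le s$. For any sequence $f$, the product rule
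$$D^a(Ff)(w)=\sum_{i=0}^{\min(a,k)}\binom aiD^iF(s-i)\,D^{a-i}f(w)$$
then yields
\begin{equation}\label{eq_leibniz}
|D^a(Ff)(w)|\le2^k\varepsilon\,(es/k)^{2k}\max_{0\le i\le\min(a,k)}|D^{a-i}f(w)|.
\end{equation}

Apply \eqref{eq_leibniz} to the two terms of $A-p=Q(\lambda-1)+(Q-p)$. For $s\le N/10$, \eqref{eq_l1} gives a total of at most $(8s/k)^{2k}e^{-N/3}\le L^{2k}e^{-N/3}\le e^{-N/4}$. This is (1). Part (2) follows from \eqref{eq_leibniz} and \eqref{eq_l2}, because $4e^{5/2}<64$.

For (3), take $R=4/z=(w+\sqrt{Ns})/(8N)$. By \eqref{eq_zbounds}, $R\ge4\sigma^{1/4}$. If $w\le\sqrt{Ns}$, then $2NR^2\le s/8\le a-k$, and the exponential factor in \eqref{eq_l3} equals $1$ for all the orders $a-i$ in \eqref{eq_leibniz}. If $w>\sqrt{Ns}$, this factor is at most $e^{2NR}\le e^{w/2}\le2^w$. In both cases,
$$|D^aA(w)|\le(8\sigma)^{2k}\sigma^{-N/4}(2/R)^w\le2^{-k}(z/2)^w.\qedhere$$
\end{proof}

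\section{Extending the function to sets of every size}\label{sec_large}
With $A$ as in Lemma \ref{lem_interpolation}, define
$$b(S)=D^{|S|}A(0),\qquad g=b*h.$$
Since $b_0(S)=D^{|S|}p(0)$, the functions $b$ and $b_0$ agree on sets of size at most $k$. Newton's formula gives $\sum_i\binom wiD^{a+i}A(0)=D^aA(w)$, and hence
\begin{equation}\label{eq_g}
g(S)=\sum_{W\subseteq S}h(W)\,D^{|S\setminus W|}A(|W|).
\end{equation}
The same identity holds with $g_0$ and $p$ in place of $g$ and $A$.

To estimate \eqref{eq_g} for large $S$, we need a bound on $h$ that does not depend on $n$. This is the only place where codegrees are used. The proof is given in the appendix.

\begin{lemma}\label{lem_global}
Let $|S|=s>M$ and $0\le w\le s$, and let $z$ be as in \eqref{eq_z}. Then
$$\sum_{W\subseteq S,\ |W|=w}|h(W)|\le z^{-w}e^{1+w/2}.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_key}]
Property (1) follows from \eqref{eq_vanish}. On sets of size at most $k$ we have $g=g_0$, so Theorem \ref{thm_small} gives (2) and (3). For (4), let $s=|S|>k$. We distinguish three ranges.

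If $s\le N/10$, then \eqref{eq_g}, Lemma \ref{lem_h} and Lemma \ref{lem_interpolation}(1) give $|g(S)-g_0(S)|\le2^ke^{-N/4}$. By Theorem \ref{thm_small}(4),
$$|g(S)|\le2^{-3k/5}+2^ke^{-kL/4}\le2^{-k/2}.$$

If $N/10<s\le M$, we use Lemma \ref{lem_interpolation}(2) and split \eqref{eq_g} according to $a=|S\setminus W|$. The terms with $a\ge s/10$ have $\min(a,N)\ge N/100$, and their values $|h(W)|$ sum to at most $2^k$. There are at most $2^{s/2}$ terms with $a<s/10$. In each of them, at least $|W|/k$ edges are needed to cover $W$, so Lemma \ref{lem_h} gives $|h(W)|\le2\cdot2^{-0.9|W|}\le2\cdot2^{-0.8s}$. Therefore
$$|g(S)|\le(8L^4)^{2k}\big(2^ke^{-kL/200}+2\cdot2^{-0.03kL}\big)\le2^{-k/2}.$$

If $s>M$, we group the terms of \eqref{eq_g} by $w=|W|$. Lemma \ref{lem_interpolation}(3) and Lemma \ref{lem_global} give
$$|g(S)|\le2^{-k}\sum_{w=0}^s2^{-w}e^{1+w/2}\le16\cdot2^{-k}\le2^{-k/2}.\qedhere$$
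\end{proof}

\section{Finite geometries and translates}\label{sec_applications}
We record some instances of Theorem \ref{thm_main}. The first extends the theorem of Ellis, Filmus and Friedgut on binary projective spaces to all large fields.

\begin{corollary}\label{cor}
For each of the following hypergraphs $\cH$, the largest $\cH$-intersecting families are exactly the kernel systems.\\
(1) The lines of a projective or affine space of any dimension $d\ge1$ over $\mathbb F_q$, for $q\ge k_0$.\\
(2) The combinatorial lines of $[k]^d$, for $k\ge k_0$ and any $d\ge1$.\\
(3) The $t$-dimensional subspaces of $PG(d,q)$, for $1\le t<d$ and $q\ge q_0(d)$.\\
(4) The left translates of a $k$-subset $B$ of a finite group, provided that $k$ is sufficiently large and $|B\cap xB|\le ck/(\log k)^7$ for all $x\ne1$.
\end{corollary}
\begin{proof}
The hypergraphs in (1) and (2) are linear. In (3), distinct edges share at most $k/q$ points and there are at most $q^{(d+1)^2}$ edges, so Theorem \ref{thm_main} applies when $q$ is large. In (4), each point lies in at most $k$ translates, so we may take $\Delta=k$.
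\end{proof}

For a prime $q$, the affine lines in (1) are the $q$-term arithmetic progressions of $\mathbb F_q^d$. Part (4) confirms the conjecture of \cite{CFGS86} on translates for the sets $B$ described there, in cyclic groups of every order. Fang and Huang suggested that their method might give cases of that conjecture.

\section{Concluding remarks}\label{sec_concluding}
Our argument gives a very large $k_0$, and it leaves Question \ref{q_linear} open for $3\le k<k_0$. The case $k=3$ would contain the triangle theorem of \cite{EFF12}. It seems out of reach of the present method. A set of $s$ points can span on the order of $s^2$ edges, while the damping in Lemma \ref{lem_interpolation} saves a factor of about $s^{-1/2}$ per point. A single edge of size three does not save enough.

\begin{question}
Does the property in Question \ref{q_linear} hold for every $k\ge3$?
\end{question}

Bounded codegree alone is not enough for Theorem \ref{thm_main}. Take disjoint sets $C$ and $V$ with $|C|=k-2$ and $|V|=4$, and let the edges be the unions of $C$ with a pair from $V$. There are only six edges, yet the sets containing $C$ and at least three points of $V$ form an $\cH$-intersecting family of density $\frac54\cdot2^{-k}$. For fixed $\Delta\ge6$, our bound on $\ell$ therefore has the right order in $k$. Copies of $K_t$ and progressions in the integers have large overlaps, and Theorem \ref{thm_main} does not apply to them.

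We do not know whether the codegree assumption is needed. R\"odl and \v Si\v najov\'a \cite{RS94} showed that for fixed $2\le j<k$ there are $k$-uniform hypergraphs on $n$ points whose edges pairwise share fewer than $j$ points, and whose independence number is $O(n^{(k-j)/(k-1)}(\log n)^{1/(k-1)})$. For $j=\lceil k/2\rceil+1$ this is $o(\sqrt n)$, so Katona's construction gives density $\frac12-o(1)$. Thus, without a codegree assumption, overlaps of size $\lceil k/2\rceil$ cannot be allowed.

\begin{question}
Is there $c>0$ such that, for large $k$, a function as in Theorem \ref{thm_key} exists for every $k$-uniform hypergraph whose edges pairwise share at most $ck$ points?
\end{question}

\appendix
\section{Proof of Lemma \ref{lem_global}}
\begin{proof}
Let $E_1,\dots,E_q$ be the edges that are heavy for $S$, and put $\sigma=s/k$. Counting pairs of points of $S$ gives
\begin{equation}\label{eq_q}
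q\le e^L\binom s2\Big/\binom{r+1}2\le e^LL^2\sigma^2.
\end{equation}
We multiply out $h$ one factor at a time. For an edge $E$ and $W\subseteq W'\subseteq S$, let
$$\pi_E(W,W')=1_{W'=W}-\sum_{U:\,W\cup U=W'}\nu_E(U).$$
For $W\subseteq S$ we then have
\begin{equation}\label{eq_chains}
h(W)=\sum_{\emptyset=W_0\subseteq W_1\subseteq\dots\subseteq W_q=W}\ \prod_{i=1}^q\pi_{E_i}(W_{i-1},W_i).
\end{equation}
Define
$$\varepsilon_E(W)=\begin{cases}z^r,&|E\cap W|\le1,\\z\,2^{-k/3}+2e^{-1/(10z)},&|E\cap W|\ge2.\end{cases}$$
We claim that
\begin{equation}\label{eq_row}
\sum_{W':\,W\subseteq W'\subseteq S}|\pi_E(W,W')|\,z^{|W'\setminus W|}\le1+\varepsilon_E(W).
\end{equation}
The left side is at most $1-x+y$, where
$$x=\sum_{U\subseteq W}\nu_E(U),\qquad y=\sum_{U\not\subseteq W}\nu_E(U)z^{|U\setminus W|}.$$
If $|E\cap W|\le1$, every set in the support of $\nu_E$ has at least $r$ points outside $W$, so $y\le z^r$. Otherwise let $j=|E\setminus W|$. By Lemma \ref{lem_nu},
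$$y\le2^{1-j}\big((1+z)^j-1\big).$$
Also $(1+z)/2\le e^{-1/2}$, because $z\le\frac15$. There are three cases.
\begin{itemize}
\item If $j\ge k/2$, then $y\le2jz\,e^{-j/2}\le2kz\,e^{-k/4}\le z\,2^{-k/3}$.
\item If $j>1/(5z)$, then $y\le2e^{-j/2}\le2e^{-1/(10z)}$.
\item If $j<k/2$ and $j\le1/(5z)$, then $y\le2^{1-j}(e^{1/5}-1)\le2^{-j-1}$. Here $|E\cap W|>2r$, so at least half of the subsets of $E\cap W$ have more than $r$ points. Hence $x\ge2^{-k}\cdot2^{k-j-1}\ge y$.
\end{itemize}
This proves \eqref{eq_row}.

By \eqref{eq_row}, the numbers $|\pi_E(W,W')|z^{|W'\setminus W|}/(1+\varepsilon_E(W))$ form a substochastic matrix. Their products along the chains starting at $\emptyset$ therefore sum to at most $1$. It follows from \eqref{eq_chains} that
$$z^w\sum_{W\subseteq S,\ |W|=w}|h(W)|\le\max\ \exp\Big(\sum_{i=1}^q\varepsilon_{E_i}(W_{i-1})\Big),$$
where the maximum is over chains in $S$ with $|W_q|=w$.

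Fix such a chain. At most $e^Lw^2$ edges contain two points of $W_q$, so
$$\sum_{i=1}^q\varepsilon_{E_i}(W_{i-1})\le qz^r+2qe^{-1/(10z)}+e^Lw^2z\,2^{-k/3}.$$
We estimate the three terms using \eqref{eq_zbounds}, \eqref{eq_q} and $L<\sigma^{1/4}$. Since $q\le\sigma^{L+3}$ and $r\ge L^6$, the first is at most $\sigma^{L+3-r/4}\le\frac12$. Since $q\le\exp(2\sigma^{1/4})$, the second is at most $2\exp(2\sigma^{1/4}-\sigma^{3/8}/320)\le\frac12$. Since $k\ge L^7$, the third is at most $32kLe^L2^{-k/3}w\le w/2$. The sum is at most $1+w/2$, as required.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BZ23} A. Berger and Y. Zhao, $K_4$-intersecting families of graphs, {\it J. Combin. Theory Ser. B} 163 (2023), 112--132.
\bibitem{CFGS86} F. R. K. Chung, P. Frankl, R. L. Graham and J. B. Shearer, Some intersection theorems for ordered sets and graphs, {\it J. Combin. Theory Ser. A} 43 (1986), 23--37.
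\bibitem{EFF12} D. Ellis, Y. Filmus and E. Friedgut, Triangle-intersecting families of graphs, {\it J. Eur. Math. Soc.} 14 (2012), 841--885.
\bibitem{EKR61} P. Erd\H os, C. Ko and R. Rado, Intersection theorems for systems of finite sets, {\it Quart. J. Math. Oxford} 12 (1961), 313--320.
\bibitem{FH26} Y. Fang and H. Huang, Extremal $K_t$-intersecting graph families for large $t$, arXiv:2611.27793.
\bibitem{F08} E. Friedgut, On the measure of intersecting families, uniqueness and stability, {\it Combinatorica} 28 (2008), 503--528.
\bibitem{FGHK90} Z. F\"uredi, J. R. Griggs, R. Holzman and D. J. Kleitman, Representations of families of triples over $GF(2)$, {\it J. Combin. Theory Ser. A} 53 (1990), 306--315.
\bibitem{G26} B. Gillott, A generalisation of the concentration-of-measure phenomenon with applications to intersection problems, arXiv:2606.30351.
\bibitem{GW89} J. R. Griggs and J. W. Walker, Anticlusters and intersecting families of subsets, {\it J. Combin. Theory Ser. A} 51 (1989), 90--103.
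\bibitem{K64} G. Katona, Intersection theorems for systems of finite sets, {\it Acta Math. Acad. Sci. Hungar.} 15 (1964), 329--337.
\bibitem{K26} P. Keevash, A non-trivial bound for 3AP-intersecting families, arXiv:2609.18870.
\bibitem{KNST26} A. Kupavskii, F. Noskov, G. Sokolov and N. Terekhov, Families that intersect in an arithmetic progression, arXiv:2610.26243.
\bibitem{LN90} N. Linial and N. Nisan, Approximate inclusion--exclusion, {\it Combinatorica} 10 (1990), 349--365.
\bibitem{NS94} N. Nisan and M. Szegedy, On the degree of Boolean functions as real polynomials, {\it Comput. Complexity} 4 (1994), 301--313.
\bibitem{RS94} V. R\"odl and E. \v Si\v najov\'a, Note on independent sets in Steiner systems, {\it Random Structures Algorithms} 5 (1994), 183--190.
\bibitem{S67} L. Solomon, The Burnside algebra of a finite group, {\it J. Combin. Theory} 2 (1967), 603--615.
\end{thebibliography}

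\end{document}
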